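# Forward-reverse Brascamp–Lieb inequalities: arbitrary Gaussian kernels and all extremizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Centered Gaussians saturate the forward-reverse Brascamp–Lieb inequality. We strengthen this theorem in two directions. First, we allow a Gaussian kernel of any signature and prove a pointwise inequality for all integrable functions, with no symmetry, centering or log-concavity assumption. This settles, for every datum, a conjecture of Nakamura and Tsuji on the inverse Brascamp–Lieb inequality. Second, in the original setting of Courtade and Liu, we show that every extremizable datum has a Gaussian extremizer, and we characterize all cases of equality, with no regularity or moment assumption.

## 1. Introduction

### 1.1 Setting

Let $I,J$ be disjoint finite sets, not both empty. Throughout, $i\in I$, $j\in J$ and $a\in I\cup J$. A *datum* consists of surjective linear maps $L_a:E\to E_a$ between Euclidean spaces, with $n_a=\dim E_a\ge1$, exponents $c_i,d_j>0$, and a quadratic form $q$ on $E$. Put $w_i=c_i$ and $w_j=-d_j$.

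A tuple $f=(f_a)$ of nonnegative integrable functions is *admissible* if
$$\prod_i f_i(L_ix)^{c_i}\le e^{-q(x)}\prod_j f_j(L_jx)^{d_j}\quad\text{for a.e. }x\in E.\tag{1}$$
Let $C$ be the supremum of $\prod_a(\int f_a)^{w_a}$ over admissible tuples of positive multiples of centered Gaussian densities. Except in Corollary 1, we assume that
$$L_I=(L_i)_i:E\to\textstyle\bigoplus_iE_i\ \text{ is onto, and $q$ is negative definite on }N=\ker L_I.\tag{2}$$
Then $C>0$. In the main case, where $E=\bigoplus_iE_i$ and the $L_i$ are the coordinate projections, (2) holds for every $q$.

### 1.2 Previous results

**Gaussian saturation.** The question is whether admissibility implies
$$\prod_i\Big(\int f_i\Big)^{c_i}\le C\prod_j\Big(\int f_j\Big)^{d_j}.\tag{3}$$

- For $q=0$ and $N=0$ it does, by Liu–Courtade–Cuff–Verdú [LCCV] and Courtade–Liu [CL]. This extends theorems of Lieb [L] and Barthe [B].
- Barthe and Wolff [BW] proved the corresponding inverse Brascamp–Lieb inequality under a non-degeneracy condition. That condition amounts to (2) together with $q\ge0$ on the $q$-orthogonal complement of $N$.
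- For arbitrary $q$, with $N=0$ and $J=\emptyset$, Nakamura and Tsuji [NT1] proved (3) for even functions. Courtade and Wang [CW] removed evenness by inserting a factor depending on the barycenters.
- For arbitrary $q$ and $J$, with $N=0$, Milman, Nakamura and Tsuji [MNT] proved Gaussian saturation when the $f_i$ are centered and all the functions are log-concave.

In [NT1, §1.2] it is conjectured that, for even inputs, Gaussians saturate the inverse Brascamp–Lieb inequality "regardless of the Brascamp–Lieb datum". It is proved there for log-concave inputs, positive exponents and coordinate projections.

**Equality.** For the forward inequality, Bennett, Carbery, Christ and Tao [BCCT] showed that extremizable data have Gaussian extremizers. Valdimarsson [V] found all extremizers, following the rank-one case in [CLL]. Böröczky, Kalantzopoulos and Xi [BKX] treated the geometric Barthe inequality. Regularized and continuous variants appear in [Am, LH].

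For forward-reverse data, [CL] describes the Gaussian extremizers. Aras's thesis [Ar] gives the equality cases of the related Anantharam–Jog–Nair inequality and ends with a discussion of forward-reverse extremizers, which we have not been able to compare with our results in detail. We know of no previous classification for general data.

### 1.3 Saturation for arbitrary kernels

For integrable $f\ge0$ define
$$f^\flat(y)=\inf_\theta\int f(u)\,e^{\langle\theta,u-y\rangle}\,du .$$
Then $f^\flat\le\int f$. Equality holds at the barycenter of $f$, by Jensen's inequality, and at $0$ if $f$ is even.

**Theorem A.** *Assume (2) and $C<\infty$. Every admissible tuple satisfies*
$$\prod_i f_i^\flat(L_ix)^{c_i}\le C\,e^{-q(x)}\prod_j f_j^\flat(L_jx)^{d_j}\qquad\text{for every }x\in E.$$
*In particular, (3) holds with the sharp constant $C$ whenever each $f_i$ is centered or even. If each $f_i$ has barycenter $L_ib$, it holds with constant $Ce^{-q(b)}$.*

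Under the Barthe–Wolff condition we can truncate the $f_i$ and choose $b$ with $q(b)\ge0$, so no centering is needed. Thus Theorem A contains the functional saturation theorems of [LCCV, CL, BW, NT1, CW]. For Lebesgue reference measures, it removes the log-concavity assumption of [MNT].

For Gaussian reference measures, [MNT] tests only Gaussians that are log-concave relative to those measures. That smaller constant is not valid for general functions, and Theorem A does not recover it.

For probability densities $p_a$ put
$$\mathcal I(p)=\int_E e^{q(x)}\prod_a p_a(L_ax)^{w_a}\,dx,$$
with the convention $0\cdot\infty=0$. Let $\mathcal I_g$, $\mathcal I_e$ and $\mathcal I_c$ be its infima over, respectively, centered Gaussian tuples, even tuples, and tuples with centered $p_i$ and arbitrary $p_j$.

**Corollary 1.** *For an arbitrary datum, $\mathcal I_c=\mathcal I_e=\mathcal I_g$, with one exception. If $L_I$ is not onto and $q$ is not negative definite on $N$, then $\mathcal I_c=\mathcal I_e=0$ and $\mathcal I_g=\infty$.*

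In particular, the Nakamura–Tsuji conjecture holds as soon as one Gaussian tuple gives a finite integral.

### 1.4 The cases of equality

Now take the setting of [CL]: $q=0$, $E=\bigoplus_iE_i$ and $C<\infty$. (We do not treat equality for $q\neq0$.) An *extremizer* is an admissible tuple with nonzero integrals for which (3) is an equality.

**Theorem B.** *If an extremizer exists, then a centered Gaussian extremizer exists.*

When extremizers exist, we may therefore change the inner products on the $E_a$ so that multiples of the standard Gaussians form one. Call such a datum *normalized*. We shall see that then $C=1$ and
$$\sum_aw_an_a=0,\qquad \Theta:=\sum_aw_aL_a^*L_a\ge0,\qquad \mathcal S:=\{S\ge0: L_aSL_a^*=\mathrm{id}\ \ \forall a\}\ne\emptyset .\tag{4}$$
Conversely, (4) defines the *geometric* data of [CL], which have $C=1$ and so are normalized.

Let $H\subseteq E$ be the span of the ranges of the elements of $\mathcal S$. Since $\mathcal S$ is compact and convex, a unique $\Sigma\in\mathcal S$ maximizes $\det(\Sigma|_H)$, and its range is $H$. Give $H$ the inner product $(h,h')=\langle\Sigma^{-1}h,h'\rangle$.

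Then $P_a=\Sigma L_a^*L_a|_H$ is an orthogonal projection of $H$. Denote its range by $H_a$. The map $L_a$ sends $H_a$ isometrically onto $E_a$ and vanishes on the orthogonal complement of $H_a$ in $H$.

Let $F_1,\dots,F_k$ be the nonzero joint eigenspaces of the $P_a$, and let $F_0$ be the orthogonal complement of their sum in $H$. Call a random vector $X$ in $E$ *split* if
$$X=x_0+Y_0+Y_1+\dots+Y_k,$$
where $x_0\in E$, the $Y_l\in F_l$ are independent, and $Y_0$ is a centered Gaussian whose covariance commutes with every $P_a$.

**Theorem C.** *Let the datum be normalized, and let $f$ be admissible with nonzero integrals. Then $f$ is an extremizer if and only if there is a split $X$ such that each $L_aX$ has density $f_a/\int f_a$ and (1) is almost surely an equality at $x=X$.*

**Corollary 2.** *Let the datum be normalized.*

1. *If $H=E$, the extremizers are, up to normalization, exactly the tuples of densities of $L_aX$ with $X$ split. This applies whenever some $L_a$ is invertible, as in the forward and inverse inequalities.*
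2. *If $k=0$, all extremizers are Gaussian. If $k\ge1$ and $\ker\Theta=H$, non-Gaussian extremizers exist.*

**Example.** When $H\ne E$, admissibility restricts the factors in a way that depends on the datum. Take $E=\mathbb R^2$ and $c_1=c_2=\frac12$, and write $x=(m+\delta,m-\delta)$. Let the $L_jx$ be $m-2\delta,\ m,\ m+2\delta$, with exponents $d,\ 1-2d,\ d$, where $0<d<\frac18$.

Then $\langle\Theta x,x\rangle=(1-8d)\delta^2$, the all-ones matrix lies in $\mathcal S$, and $H=F_1=\ker\Theta$. Up to translation and constants, an extremizer consists of five copies of a density $\sigma$ satisfying, almost everywhere,
$$\sqrt{\sigma(m+\delta)\sigma(m-\delta)}\le\sigma(m-2\delta)^d\,\sigma(m)^{1-2d}\,\sigma(m+2\delta)^d .$$
There are non-Gaussian solutions by Corollary 2. None has bounded support, as one sees by taking $m\pm\delta$ near the ends of the support. So the permitted factors are neither all densities, as in [V], nor all log-concave densities, as in the Prékopa–Leindler inequality.

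### 1.5 Sources of the method

Both proofs use K. Ball's convolution argument (see [BCCT, §6]). Its use with even functions and the central limit theorem comes from [NT1]. Reductions from centered to even functions appear in [NT2, CW], and Step 1 below follows [CW]. Section 4 follows the pattern of [BCCT, §6], and the $F_l$ are analogues of the independent subspaces of [V].

The main additions are a compactness argument that needs no log-concavity, the coupling of Lemma 6, and the commutation property of $\Sigma$ in Lemma 10.

## 2. Proof of Theorem A

We take all integrable functions to be Borel and finite-valued unless stated otherwise. We write $\gamma_K$ for the centered Gaussian density with covariance $K$, and $\gamma_t$ when $K=t\,\mathrm{id}$.

A tuple $p$ of probability densities has *level* $R>0$ if
$$R\prod_ip_i(L_ix)^{c_i}\le e^{-q(x)}\prod_jp_j(L_jx)^{d_j}\quad\text{a.e.}\tag{5}$$
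Normalizing an admissible $f$ with nonzero integrals gives a tuple of level $\prod_a(\int f_a)^{w_a}$. Thus $C$ is the supremum of the levels of centered Gaussian tuples.

Using the $q$-orthogonal complement of $N$, we identify $E$ with $(\bigoplus_iE_i)\oplus N$. We write $x=(x',z)$, so that $L_ix=x_i$ and $q(x)=q(x')+q(z)$.

**Lemma 3.** *If (5) holds, there are Borel null sets $\mathcal N_a\subset E_a$ such that it holds at every $x$ with $L_ax\notin\mathcal N_a$ for all $a$.*

*Proof.* Let $\mathcal N_a$ contain the points where $p_a$ is not approximately continuous. As the $L_a$ are surjective, both sides of (5) are approximately continuous at the stated points $x$. ∎

### 2.1 Doubling

For a density $g$, put
$$g^{[s]}(y)=g\Big(\frac{s+y}{\sqrt2}\Big)g\Big(\frac{s-y}{\sqrt2}\Big),\qquad Tg(s)=\int g^{[s]}(y)\,dy .$$
The function $g^{[s]}$ is even. The function $Tg$ is the density of $(Y+Y')/\sqrt2$ for independent $Y,Y'$ with density $g$.

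Suppose that $p$ has level $R$ for $q+\ell$, where $\ell$ is a linear form. This means that (5) holds with $q+\ell$ in place of $q$. Multiplying the inequalities at $(s\pm x)/\sqrt2$ gives, for every $s$ and a.e. $x$,
$$R^2\prod_ip_i^{[L_is]}(L_ix)^{c_i}\le e^{-q(s)-\sqrt2\ell(s)}\,e^{-q(x)}\prod_jp_j^{[L_js]}(L_jx)^{d_j}.$$
For a.e. $s$ all the integrals $Tp_a(L_as)$ are finite. If those with $a\in I$ are positive, this inequality shows that all are positive. Normalizing, we obtain:

> **(D)** If the normalized tuples $(p_a^{[L_as]})_a$ lie in a class whose levels for $q$ are at most $R_*$, then $Tp$ has level $R^2/R_*$ for $q+\sqrt2\,\ell$.

### 2.2 Even functions

**Proposition 4.** *If a tuple $p$ of even densities has level $R$, then $R\le C$.*

*Proof.* **Step 1: we may assume that $q$ is positive definite on each $E_i$.**

Suppose $q(e)<0$ for a unit vector $e\in E_i$. For small $\delta>0$, the form $q+\delta\sum_j|L_j\cdot|^2$ is negative definite on $\mathbb Re\oplus N$. Hence, for large $M$,
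$$q(x)+\delta\sum_j|L_jx|^2\le M\big(|x'|^2-\langle x',e\rangle^2\big).$$
This yields admissible Gaussians with $f_a(0)=1$, in which the variance of $f_i$ in direction $e$ tends to infinity while everything else stays fixed. That contradicts $C<\infty$. So $q\ge0$ on each $E_i$.

Now multiply each $p_i$ by $e^{-\varepsilon|y|^2/c_i}$ and normalize. The new tuple has a level $R_\varepsilon$ for $q+\varepsilon|x'|^2$, with $R_\varepsilon\to R$ as $\varepsilon\to0$. Enlarging $q$ does not increase $C$, so it suffices to treat the new form.

**Step 2: regularizing the $p_j$.**

Call a positive function $g$ *$\Lambda$-regular* if $\log g(y)+\Lambda|y|^2/2$ is convex. We show that, at an arbitrarily small loss of level, the $p_j$ may be assumed $\Lambda$-regular for some $\Lambda>0$.

Fix $\eta\in(0,1)$. By Lusin's theorem, choose symmetric compact sets $A_i$ disjoint from $\mathcal N_i$, with $p_i|_{A_i}$ continuous and $\int_{A_i}p_i\ge1-\eta$. Put $\varphi_i=p_i1_{A_i}$.

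By the Vitali–Carathéodory theorem, choose even lower semicontinuous $\psi_j\ge p_j$, infinite on $\mathcal N_j$, with $\int\psi_j\le1+\eta$. We may also arrange that $\psi_j$ dominates a positive multiple of $e^{-|y|}$. By Lemma 3,
$$R\prod_i\varphi_i(x_i)^{c_i}\le e^{-q(x)}\prod_j\psi_j(L_jx)^{d_j}\quad\text{for all }x.\tag{6}$$

We claim that, for small $t>0$, (6) remains true with $(1-\eta)R$ in place of $R$ and $\psi_j*\gamma_t$ in place of $\psi_j$. Otherwise there are $t_n\to0$ and violating points $x^n$. Their components $x_i^n$ lie in $A_i$. Their $N$-components are bounded, because $q$ is negative definite on $N$ and $\psi_j*\gamma_t\ge\eta'e^{-|y|}$ for some $\eta'>0$ and all $t\le1$. So we may assume $x^n\to x$.

Lower semicontinuity and Fatou's lemma give $\liminf_n\psi_j*\gamma_{t_n}(L_jx^n)\ge\psi_j(L_jx)$. Therefore
$$0<e^{-q(x)}\prod_j\psi_j(L_jx)^{d_j}\le(1-\eta)R\prod_i\varphi_i(x_i)^{c_i}<\infty,$$
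which contradicts (6). Since $\psi_j*\gamma_t$ is even and $1/t$-regular, normalizing completes the step.

Fix $\Lambda$. Let $\mathcal R$ be the class of tuples of even densities with $\Lambda$-regular $p_j$, and let $R_*>0$ be the supremum of their levels. It remains to prove $R_*\le C$.

**Step 3: compactness.** *We have $R_*<\infty$. Every sequence in $\mathcal R$ with levels tending to $R_*$ has a subsequence converging weakly, as probability measures, to a tuple in $\mathcal R$ of level $R_*$.*

Let $g$ be a $\Lambda$-regular density on $\mathbb R^n$, and put $\xi=\nabla\log g(y)$ at a point of differentiability. Integrating $g(y+h)\ge g(y)e^{\langle\xi,h\rangle-\Lambda|h|^2/2}$ in $h$ gives
$$g(y)\,e^{|\xi|^2/2\Lambda}\le(\Lambda/2\pi)^{n/2}.$$
So such densities are uniformly bounded and uniformly Lipschitz. They satisfy $g(y)^2\le e^{\Lambda|h|^2}g(y+h)g(y-h)$. Hence a locally uniform limit of them is either identically zero or $\Lambda$-regular.

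Let $p\in\mathcal R$ have level $R$. Since the $p_j$ are continuous, (5) holds for a.e. $x'$ and all $z$. Put $z=0$ and take the geometric mean over all sign changes $x_i\mapsto\pm x_i$. The mixed terms of $q$ cancel, and we obtain
$$R\prod_im_i\le M,\qquad m_i:=\operatorname*{ess\,sup}_{y\in E_i}\ p_i(y)^{c_i}e^{q(y)},$$
with $M$ independent of $p$. Since $\int p_i=1$ and $q$ is positive definite on $E_i$, each $m_i$ is bounded below by a positive constant. Hence $R_*<\infty$. Moreover, if $R\ge R_*/2$, each $p_i$ lies below a fixed multiple of $e^{-q/c_i}$.

Now let $p^n\in\mathcal R$ have levels $R_n\to R_*$. Along a subsequence, $p_i^n$ converges weak-$*$ in $L^\infty$ to an even probability density $p_i$, and $p_j^n\to p_j$ locally uniformly. For balls $B_i\subset E_i$ and any $z$,
$$R_n\prod_i\Big(\frac1{|B_i|}\int_{B_i}p_i^n\Big)^{c_i}\le\sup_{x'\in\prod B_i}e^{-q(x',z)}\prod_jp_j^n(L_j(x',z))^{d_j}.$$
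Let $n\to\infty$ and then shrink the balls to Lebesgue points. This gives (5) for $p$ with $R=R_*$. In particular no $p_j$ is identically zero.

Fatou's lemma gives $\int p_j\le1$. Strict inequality would produce, after normalization, a member of $\mathcal R$ with level above $R_*$. So $\int p_j=1$, and the step is proved.

**Step 4: the central limit theorem.**

If $g$ is $\Lambda$-regular, then $\log g^{[s]}(y)+\Lambda(|s|^2+|y|^2)/2$ is convex in $(s,y)$. So $g^{[s]}$ is $\Lambda$-regular, and so is $Tg$, by Hölder's inequality.

By Step 3, some $p\in\mathcal R$ has level $R_*$. By (D), every $T^np$ is a member of $\mathcal R$ of level $R_*$. By Step 3 again, a subsequence converges weakly to a tuple $p^\infty$ of level $R_*$.

Let $\phi$ be the characteristic function of $p_a$, which is real. For small $\xi$, the quantity $\phi(\xi/\sqrt m)^m$ has a positive limit along our subsequence of $m=2^n$. So $m(1-\phi(\xi/\sqrt m))$ is bounded along it. Fatou's lemma shows that $p_a$ has finite second moments. By the central limit theorem, $p^\infty$ is a centered Gaussian tuple. Hence $R_*\le C$. ∎

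### 2.3 Centered functions

**Proposition 5.** *Let $p$ have level $R$ for $q+\ell$, with $\ell$ linear. If the $p_i$ are bounded, compactly supported and centered, then $R\le C$.*

*Proof.* By Proposition 4, (D) applies to every tuple with $R_*=C$. So, with $m=2^n$, the tuple $T^np$ has level $C(R/C)^m$ for $q+\sqrt m\,\ell$.

Let $X$ have independent components, with $X_i\sim T^np_i$ and with $N$-component uniform on the unit ball. Then $\mathbb E\ell(X)=0$, and $\mathbb Eq(X)$ does not depend on $n$.

The support of $X$ has radius $O(\sqrt m)$, and its density is bounded by $m^{O(1)}$. Hence the density of each $L_jX$ is also bounded by $m^{O(1)}$. Jensen's inequality gives
$$\mathbb E\log T^np_j(L_jX)\le\log\mathbb E\,T^np_j(L_jX)\le O(\log m)$$
and
$$\mathbb E\log T^np_i(X_i)\ge-\log|\operatorname{supp}T^np_i|\ge-O(\log m).$$
Take logarithms in the level inequality for $T^np$, evaluate at $X$, and take expectations. We get $m\log(R/C)\le O(\log m)$. Thus $R\le C$. ∎

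### 2.4 Conclusion

Fix $x$ and replace each $f_a$ by $f_a(L_ax+\cdot)$. This replaces $q$ by $q(x)+q+\ell$ for a linear form $\ell$, and we must estimate the $f_a^\flat(0)$. We may assume $f_i^\flat(0)>0$ for all $i$.

Then $f_i$ has positive mass in every half-space $\{\langle\theta,y\rangle>0\}$ with $\theta\neq0$. Otherwise $\int f_ie^{t\langle\theta,y\rangle}\to0$ as $t\to\infty$.

Put $f_{i,n}=\min(f_i,n)1_{\{|y|\le n\}}$ and $M_{i,n}(\theta)=\int f_{i,n}e^{\langle\theta,y\rangle}$. By compactness of the sphere, there is $n_0$ with
$$\inf_{|\theta|=1}\int f_{i,n_0}\langle\theta,y\rangle_+>0 .$$
So for $n\ge n_0$ the function $M_{i,n}$ is coercive and has a minimizer $\theta_{i,n}$. The function $f_{i,n}e^{\langle\theta_{i,n},y\rangle}$ is centered. The minimizers are bounded, because $M_{i,n_0}(\theta_{i,n})\le M_{i,n}(\theta_{i,n})\le\int f_i$. Passing to convergent subsequences and using Fatou's lemma gives
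$$\liminf_nM_{i,n}(\theta_{i,n})\ge f_i^\flat(0).$$

Choose any $\theta_j$ for which $f_je^{\langle\theta_j,y\rangle}$ is integrable. Multiplying the functions by such exponentials changes only $\ell$. Proposition 5 therefore gives
$$\prod_iM_{i,n}(\theta_{i,n})^{c_i}\le Ce^{-q(x)}\prod_j\Big(\int f_je^{\langle\theta_j,y\rangle}\Big)^{d_j}.$$
Let $n\to\infty$ and take the infimum over the $\theta_j$. This proves Theorem A. ∎

## 3. Proof of Corollary 1

Clearly $\mathcal I_c,\mathcal I_e\le\mathcal I_g$.

**Case 1: (2) holds.** We may assume $\mathcal I_g>0$. Add an index $0$ to $J$, with $L_0=\mathrm{id}_E$ and $d_0=1$. If a centered Gaussian tuple $(p,p_0)$ has level $R$, then $Re^q\prod_a(p_a\circ L_a)^{w_a}\le p_0$, so $R\,\mathcal I(p)\le1$. Hence the enlarged datum has $C\le1/\mathcal I_g$.

Now let the $p_i$ be centered or even, with $\mathcal I(p)<\infty$. Let $f_0$ be the integrand of $\mathcal I(p)$. Then $(p,f_0)$ is admissible, and Theorem A gives $1\le C\,\mathcal I(p)$. So $\mathcal I(p)\ge\mathcal I_g$.

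**Case 2: $L_I$ is onto and $q(z)\ge0$ for some nonzero $z\in N$.** We show that $\mathcal I(p)=\infty$ for every $p$.

For a.e. $x$, each function $t\mapsto p_j(L_j(x+tz))$ is constant or integrable. So all of them are bounded on a symmetric set of $t$ of infinite measure. The functions $p_i(L_i(x+tz))$ do not depend on $t$, and they are all positive for a set of $x$ of positive measure. Also $\max_\pm q(x\pm tz)\ge q(x)$. The integral along each such line is therefore infinite, and Tonelli's theorem applies.

**Case 3: $L_I$ is not onto.** Choose $(\xi_i)_i$ such that none of the vectors $(\pm\xi_i)_i$ lies in the range of $L_I$. Even densities $p_i$ supported near $\pm\xi_i$ give $\mathcal I(p)=0$. Thus $\mathcal I_c=\mathcal I_e=0$.

If $q(z)\ge0$ for some nonzero $z\in N$, the quadratic form in the exponent of any Gaussian integrand is nonnegative at $z$. So $\mathcal I_g=\infty$.

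Otherwise, take a relation $\sum_iL_i^*e_i=0$ in which some $e_{i_0}$ is a unit vector. The form
$$q_1(x)=\sum_i|L_ix|^2-\langle e_{i_0},L_{i_0}x\rangle^2$$
is nonnegative and vanishes only on $N$. Hence $q+\delta\sum_j|L_j\cdot|^2-Mq_1$ is negative definite for small $\delta$ and large $M$. As in Step 1, this gives Gaussians with $f_a(0)=1$ for which $\int e^q\prod_a(f_a\circ L_a)^{w_a}$ stays bounded, $\int f_{i_0}\to\infty$, and the other functions are fixed. So $\mathcal I_g=0$. ∎

## 4. Operations on extremizers and proof of Theorem B

From now on $q=0$, $E=\bigoplus_iE_i$ and $C<\infty$. By [CL], or by Theorem A, every level is at most $C$. Let $\mathcal E$ be the set of tuples of densities of level $C$. These are exactly the extremizers divided by their integrals.

Dilating all densities by $\lambda\ne0$ multiplies the level by $|\lambda|^{\sum w_an_a}$. So $\sum_aw_an_a=0$, and $\mathcal E$ is invariant under dilations. It is also invariant under the translations $p_a\mapsto p_a(\cdot-L_ax_0)$.

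Call $x$ a *contact point* of $p\in\mathcal E$ if all the $p_a(L_ax)$ lie in $(0,\infty)$ and $C\prod_ap_a(L_ax)^{w_a}=1$.

We use multimarginal Kantorovich duality [Kel] in the following form. Let $\mu_a$ be Borel probability measures on finitely many Polish spaces $\Omega_a$, and let $\kappa:\prod_a\Omega_a\to[0,\infty]$ be lower semicontinuous. Then the minimum of $\int\kappa\,d\pi$ over couplings $\pi$ of the $\mu_a$ is attained. It equals the supremum of $\sum_a\int\varphi_a\,d\mu_a$ over bounded Borel $\varphi_a$ with $\sum_a\varphi_a(y_a)\le\kappa(y)$.

**Lemma 6.** *For each $p\in\mathcal E$ there is a random vector $X$ in $E$ such that $L_aX\sim p_a$ for all $a$ and $X$ is almost surely a contact point of $p$.*

We call $X$ a *contact coupling* of $p$. Since the $L_aX$ have densities, the statement does not depend on the chosen versions of the $p_a$.

*Proof.* Let $\Omega_a=\{p_a>0\}\setminus\mathcal N_a$. This Borel set has a finer Polish topology, with the same Borel sets, in which $p_a$ is continuous [Kec, §13]. Define
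$$\kappa(y)=-\log C-\sum_aw_a\log p_a(y_a)$$
if $y_j=L_j((y_i)_i)$ for all $j$, and $\kappa(y)=\infty$ otherwise. This function is lower semicontinuous, and it is nonnegative by Lemma 3.

Let the $\varphi_a$ be bounded with $\sum_a\varphi_a\le\kappa$. For $0<\varepsilon\le1$ we also have $\varepsilon\sum_a\varphi_a\le\kappa$. Hence the functions $p_ae^{\varepsilon\varphi_a/w_a}$, extended by zero outside $\Omega_a$, satisfy (5) with $R=C$. Since levels are at most $C$,
$$\prod_a\Big(\int p_ae^{\varepsilon\varphi_a/w_a}\Big)^{w_a}\le1 .$$
Differentiating at $\varepsilon=0$ gives $\sum_a\int\varphi_ap_a\le0$. By duality, some coupling has $\kappa=0$ almost surely. Take $X=(y_i)_i$ under this coupling. ∎

In particular, if the $p_i$ have finite first or second moments, so do all the $p_a$. In that case
$$\operatorname{mean}(p_a)=L_a\big((\operatorname{mean}(p_i))_i\big).\tag{7}$$

**Lemma 7.** *Let $p,p'\in\mathcal E$.*

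1. *The tuple $p*p'=(p_a*p'_a)_a$ lies in $\mathcal E$.*
2. *If $s$ is a contact point of $p*p'$, with the convolutions defined pointwise by their integrals, then $\mathcal E$ contains the tuple*
$$\rho_a(y)=\frac{p_a(y)\,p_a'(L_as-y)}{p_a*p_a'(L_as)} .$$
3. *A tuple of densities that is a weak limit of a sequence in $\mathcal E$ lies in $\mathcal E$.*
4. *If $p$ has finite second moments and covariances $K_a$, then $(\gamma_{K_a})_a\in\mathcal E$.*

*Proof.* For each $s$, the functions $p_a(y)p_a'(L_as-y)$ satisfy (5) with $R=C^2$. They are integrable for a.e. $s$, and (3) then gives part 1. Dividing by the contact identity at $s$ gives part 2.

For part 3, note that $\mathcal E$ is closed in $L^1$, as one sees by passing to a.e. convergent subsequences. Let $\rho^n\in\mathcal E$ converge weakly to a tuple of densities $\rho$, and let $p^\lambda$ be the dilate of $p$ by $\lambda$. Convolution with a fixed density turns weak convergence into $L^1$ convergence. (For a density in $C_c$ this follows from Scheffé's lemma, and in general by approximation.) Hence $\rho*p^\lambda\in\mathcal E$. Letting $\lambda\to0$ gives $\rho\in\mathcal E$.

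For part 4, use (7) to translate so that all the $p_a$ are centered. Then apply part 1, dilation invariance, the central limit theorem and part 3. ∎

**Proof of Theorem B.** By Lemma 7(4), it suffices to find a member of $\mathcal E$ with finite second moments. Suppose that $p\in\mathcal E$ has $\int|y|^rp_i<\infty$ for all $i$, as is always the case for $r=0$. We show how to gain one moment.

For $\lambda\in[1,2]$ and $z\in E_i$ put
$$G_i(\lambda,z)=\int|y|^{r+1}p_i(y)\,p_i(z+\lambda y)\,dy .$$
For fixed $u$ and $y\ne0$, the set $\{\lambda:|u-\lambda y|\le M\}$ has length at most $2M/|y|$. Substituting $u=z+\lambda y$ gives
$$\int_1^2\int_{|z|\le M}G_i(\lambda,z)\,dz\,d\lambda\le2M\int|y|^rp_i<\infty .$$
So we can fix $\lambda$ such that every $G_i(\lambda,\cdot)$ is finite a.e.

Let $p_a'(y)=\lambda^{n_a}p_a(-\lambda y)$, so that $p'\in\mathcal E$. A contact coupling of $p*p'$ has absolutely continuous marginals. Hence some contact point $s$ satisfies $G_i(\lambda,-\lambda L_is)<\infty$ for all $i$. The tuple $\rho\in\mathcal E$ of Lemma 7(2) then has $\int|y|^{r+1}\rho_i<\infty$. Applying this argument twice proves the theorem. ∎

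## 5. Proof of Theorem C

Let the datum be normalized, and let $X$ be a contact coupling of the standard Gaussians. Then $\operatorname{Cov}X\in\mathcal S$. For this tuple, (5) reads $\log C\le\frac12\langle\Theta x,x\rangle$, with equality somewhere. So $\Theta\ge0$ and $C=1$, which establishes (4).

Since $\operatorname{tr}(\Theta\Sigma)=\sum_aw_an_a=0$, we have
$$\Theta|_H=0,\qquad\sum_aw_aP_a=0.\tag{8}$$
In particular, for each $l\ge1$ the $w_a$ with $F_l\subseteq H_a$ sum to zero.

A nonzero $h\in H$ has $L_ih\ne0$, and so $P_ih\ne0$, for some $i$. Therefore:

> **(†)** Every nonzero subspace of $H$ that is invariant under all the $P_i$ meets some $H_i$ nontrivially. In particular, each $F_l$ with $l\ge1$ lies in some $H_i$.

Call a tuple of densities $p$ *split* if $L_aX\sim p_a$ for all $a$, for some split $X$.

### 5.1 Split tuples

**Lemma 8.**

1. *If $X$ is split and each $L_aX$ has a density $p_a$, then $\prod_ap_a(L_aX)^{w_a}=1$ almost surely. If also $H=E$, then $p\in\mathcal E$.*
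2. *A tuple of densities that is a weak limit of split tuples is split.*

*Proof.* By (†), each $Y_l$ with $l\ge1$ has a density $\sigma_l$ on $F_l$. The covariance $\Gamma$ of $Y_0$ is invertible on $F_0$, by (†) applied to its kernel. For $h=\sum_lh_l\in H$, a version of $p_a$ is therefore given by
$$\log p_a(L_a(x_0+h))=-\tfrac12(\Gamma^{-1}P_ah_0,h_0)-\tfrac12\operatorname{tr}_{F_0}\big(P_a\log(2\pi\Gamma)\big)+\sum_{l\ge1:\,F_l\subseteq H_a}\log\sigma_l(h_l).$$
By (8), the sum of these expressions with weights $w_a$ is zero whenever all $\sigma_l(h_l)>0$. This holds almost surely at $X$. If some $\sigma_l(h_l)=0$, then by (†) the left side of (5) vanishes at $x_0+h$. Part 1 follows.

For part 2, the corresponding split vectors are tight, since their $E_i$-components converge in law. Decompose $E=H^\perp\oplus F_0\oplus\dots\oplus F_k$. A vector is split exactly when its components are independent, the first is constant, and the second is Gaussian with covariance commuting with the $P_a$. These properties pass to weak limits. ∎

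The main task is to show that every $p\in\mathcal E$ is split.

### 5.2 Contact points after smoothing

Let $p\in\mathcal E$ have finite second moments, and let $X$ be a contact coupling of $p$. For $t>0$ put
$$u_a=\log(p_a*\gamma_t),\qquad\Delta(x)=-\sum_aw_au_a(L_ax),\qquad v(x)=(\nabla u_i(x_i))_i\in E .$$
These functions are smooth, and $\Delta\ge0$ by Lemma 7(1). Let $Z$ be a centered Gaussian vector in $E$ with covariance $\Sigma$, independent of $X$.

**Lemma 9.** *The function $\Delta$ vanishes on $\operatorname{supp}X+H$. At every zero $x$ of $\Delta$,*
$$\nabla u_a(L_ax)=L_av(x)\quad\text{for all }a,\tag{9}$$
*and the centered Gaussians with covariances $t\,\mathrm{id}+t^2\nabla^2u_a(L_ax)$ form a member of $\mathcal E$.*

*Proof.* We have $|u_a(y)|\le M(1+|y|^2)$ for some $M$. So $\mathbb E\Delta(X')$ has the same finite value for all $X'$ with $L_aX'\sim p_a*\gamma_t$ for every $a$. A contact coupling of $p*\gamma_t$ shows that this value is zero. The vector $X+\sqrt tZ$ has these marginals. So $\Delta$ vanishes on its support, which contains $\operatorname{supp}X+H$.

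At a zero $x$ of $\Delta$, Lemma 7(2) shows that the densities proportional to $p_a(y)\gamma_t(L_ax-y)$ form a member of $\mathcal E$. Their means are $L_ax+t\nabla u_a(L_ax)$, and their covariances are $t\,\mathrm{id}+t^2\nabla^2u_a(L_ax)$. Apply (7) and Lemma 7(4). ∎

### 5.3 Gaussian extremizers commute with $\Sigma$

**Lemma 10.** *Let $(\gamma_{K_a})_a\in\mathcal E$, and put $K=\bigoplus_iK_i$. Then $K\Sigma=\Sigma K$, and $L_aK=K_aL_a$ on $H$. Consequently $K$ restricts to an operator on $H$ that is self-adjoint for $(\cdot,\cdot)$ and commutes with every $P_a$.*

*Proof.* Apply Lemma 9 to this tuple. Here $\Delta$ is a constant plus a quadratic form, is nonnegative, and has zeros. So its zero set is a linear subspace. It contains a coset of $H$, and hence contains $H$. Thus (9) gives
$$(K_a+t)^{-1}L_ah=L_a(K+t)^{-1}h\qquad(h\in H,\ t>0).$$
Let $\Pi^\lambda$ and $\Pi_a^\lambda$ be the spectral projections of $K$ and $K_a$. Comparing partial fractions in $t$ gives $L_a\Pi^\lambda=\Pi_a^\lambda L_a$ on $H$. In particular $L_aK=K_aL_a$ on $H$.

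Put $\Sigma'=\sum_\lambda\Pi^\lambda\Sigma\Pi^\lambda$. Since $L_a\Pi^\lambda\Sigma^{1/2}=\Pi_a^\lambda L_a\Sigma^{1/2}$,
$$L_a\Sigma'L_a^*=\sum_\lambda\Pi_a^\lambda L_a\Sigma L_a^*\Pi_a^\lambda=\mathrm{id}.$$
So $\Sigma'\in\mathcal S$. Its range $\sum_\lambda\Pi^\lambda H$ therefore lies in $H$, and each $\Pi^\lambda$ preserves $H$.

Now $\Sigma'$ is the average of $O\Sigma O$ over the orthogonal maps $O=\sum_\lambda\pm\Pi^\lambda$, all of which preserve $H$. Concavity of $\log\det$ gives $\det(\Sigma'|_H)\ge\det(\Sigma|_H)$. By uniqueness of the maximizer, $\Sigma'=\Sigma$. Hence $K$ commutes with $\Sigma$, and $K|_H$ is self-adjoint for $(\cdot,\cdot)$.

Finally, $P_aK|_H=\Sigma L_a^*K_aL_a|_H$ is also self-adjoint for $(\cdot,\cdot)$. So $P_a$ and $K|_H$ commute. ∎

### 5.4 A splitting lemma

**Lemma 11.** *Let $W$ be a smooth function on $H$ whose Hessian commutes everywhere with every $P_a$. Then $W(h)=\sum_{l=0}^kW_l(h_l)$, where $W_0$ is a polynomial of degree at most two.*

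*Proof.* The Hessian preserves the joint eigenspaces $F_1,\dots,F_k$, and hence also $F_0$. This gives the decomposition.

Let $\tau$ be the third derivative of $W$ at any point. It is a symmetric trilinear form in which each $P_a$ can be moved from one argument to another. Thus
$$\tau(P_aP_bx,y,z)=\tau(x,P_ay,P_bz)=\tau(P_bP_ax,y,z).$$
The subspace $U=\{x:\tau(x,\cdot,\cdot)=0\}$ is therefore invariant under the $P_a$ and contains the ranges of their commutators. So $U^\perp$ is invariant and the $P_a$ commute on it. It follows that $U^\perp\subseteq F_1\oplus\dots\oplus F_k$, that is, $F_0\subseteq U$. Hence the third derivative of $W_0$ vanishes. ∎

### 5.5 Every extremizer is split

**Step 1: finite second moments.** Let $p\in\mathcal E$ have finite second moments, and use the notation of §5.2. Translate so that $\mathbb EX=0$. Put $K_a=\operatorname{Cov}(p_a)$. By Lemma 7(4), Lemma 10 applies to these covariances. Hence $0\le K\Sigma\le\|K\|\Sigma$ and
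$$L_aK\Sigma L_a^*=K_a=L_a(\operatorname{Cov}X)L_a^* .$$
With $\varepsilon=1/\|K\|$, the operator $\Sigma-\varepsilon K\Sigma+\varepsilon\operatorname{Cov}X$ therefore lies in $\mathcal S$ and dominates $\varepsilon\operatorname{Cov}X$. So the range of $\operatorname{Cov}X$ lies in $H$, and $X\in H$ almost surely. By Lemma 9, $\Delta=0$ on $H$.

For $h\in H$ we have $Dv(h)=\bigoplus_i\nabla^2u_i(h_i)$. By Lemmas 9 and 10, this operator preserves $H$, is self-adjoint there, and commutes with every $P_a$. In particular $v(H)\subseteq v(0)+H$. But $X+\sqrt tZ\in H$ almost surely, and
$$\mathbb E\,v(X+\sqrt tZ)=\Big(\int\nabla(p_i*\gamma_t)\Big)_i=0 .$$
So $v(H)\subseteq H$.

It follows that $v|_H$ is the gradient, for $(\cdot,\cdot)$, of a function $W$ satisfying the hypothesis of Lemma 11. Since the Hessian of $W$ commutes with $P_a$,
$$W(h)=W(P_ah)+W(h-P_ah)-W(0).\tag{10}$$
For $h,h'\in H_a$, (9) gives $\langle\nabla u_a(L_ah),L_ah'\rangle=(v(h),h')$. Hence
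$$W=u_a\circ L_a+\text{const}\quad\text{on }H_a.\tag{11}$$

By (11), $e^W$ is integrable on each $H_i$. By (†), each $e^{W_l}$ with $l\ge1$ is then integrable. The eigenspaces of the constant Hessian of $W_0$ are invariant under the $P_a$. By (†), each meets some $H_i$ nontrivially, so every eigenvalue is negative.

Thus $e^W$ is a multiple of the density on $H$ of a split vector $\widetilde X$. By (10) and (11), $L_a\widetilde X\sim p_a*\gamma_t$. So $p*\gamma_t$ is split for every $t>0$. Letting $t\to0$ and using Lemma 8(2), we conclude that $p$ is split.

**Step 2: the general case.** Let $p\in\mathcal E$ be arbitrary. For $t\ge1$, let $X^t$ be a contact coupling of $p*\gamma_t$. Since $X_i^t\sim p_i*\gamma_t$, the vectors $X^t/\sqrt t$ are tight. So there are contact points $s_t$ of $p*\gamma_t$ with $|s_t|\le M\sqrt t$, where $M$ is independent of $t$.

By Lemma 7(2), the densities
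$$\rho_a^t(y)\ \propto\ p_a(y)\exp\Big(\frac{\langle L_as_t,y\rangle}{t}-\frac{|y|^2}{2t}\Big)$$
form a member of $\mathcal E$. They have finite second moments, so $\rho^t$ is split by Step 1. The exponential factor is at most $e^{|L_as_t|^2/2t}$, which is bounded uniformly in $t$, and it tends pointwise to $1$ as $t\to\infty$. Hence $\rho^t\to p$ in $L^1$. By Lemma 8(2), $p$ is split.

### 5.6 Completion of the proofs

**Proof of Theorem C.** Put $p_a=f_a/\int f_a$. Whenever $X$ is split and $L_aX\sim p_a$ for all $a$, Lemma 8(1) gives
$$\prod_af_a(L_aX)^{w_a}=\prod_a\Big(\int f_a\Big)^{w_a}\quad\text{almost surely.}$$
Since $C=1$, for such an $X$ almost sure equality in (1) is equivalent to equality in (3). If $f$ is an extremizer, such an $X$ exists by §5.5. ∎

**Proof of Corollary 2.** Part 1 follows from §5.5 and Lemma 8(1). If some $L_a$ is invertible, then $L_a\Sigma L_a^*=\mathrm{id}$ forces $H=E$. The first assertion of part 2 is immediate from Theorem C.

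Now suppose $k\ge1$ and $\ker\Theta=H$. Take a nonzero $\chi\in C_c^\infty(F_1)$. If $F_1\subseteq H_a$, define $\chi_a$ on $E_a$ by $\chi_a(L_ah)=\chi(h_1)$, where $h_1$ is the $F_1$-component of $h\in H$. Otherwise put $\chi_a=0$. In both cases $\nabla\chi_a(L_ah)=L_a\operatorname{grad}\chi(h_1)$, with the gradient taken in $F_1$.

By (8), the function $G=\sum_aw_a\,\chi_a\circ L_a$ and its gradient vanish on $H$. Its Hessian is bounded, so
$$|G(x)|\le M\operatorname{dist}(x,H)^2\le M'\langle\Theta x,x\rangle .$$
For small $\varepsilon>0$, the functions $f_a(y)=e^{-|y|^2/2-\varepsilon\chi_a(y)}$ are therefore admissible, with equality in (1) on $H$. They are proportional to the densities of $L_aX$, where $X$ is the split vector with density proportional to $e^{-(h,h)/2-\varepsilon\chi(h_1)}$ on $H$. By Theorem C they form an extremizer, and by (†) it is not Gaussian. ∎
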